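\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{tm}{Theorem}[subsection]
\newtheorem{lm}[tm]{Lemma}
\newtheorem{pr}[tm]{Proposition}
\newtheorem{cor}[tm]{Corollary}
\newtheorem{rmk}[tm]{Remark}
\newtheorem{defi}[tm]{Definition}
\newenvironment{pf}{\noindent{\em Proof.}}{\hspace*{\fill}$\Box$\medskip}
\newcommand\Q{{\mathbb Q}}
\newcommand\R{{\mathbb R}}
\newcommand\Z{{\mathbb Z}}
\newcommand\PP{{\mathbb P}}
\newcommand\HH{{\mathbf H}}
\newcommand\cH{{\mathcal H}}
\newcommand\cO{{\mathcal O}}
\newcommand\cU{{\mathcal U}}
\newcommand\cB{{\mathcal B}}
\newcommand\Wt{{\mathsf W}}
\newcommand\ch{{\rm ch}}
\newcommand\Gr{{\rm Gr}}
\newcommand\Mot{{\rm Mot}}
\newcommand\dv{{\rm div}}
\newcommand\pt{{\rm pt}}

\title{The Hodge Index Theorem and the topology of semismall maps
in mixed characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

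\begin{document}\maketitle

\begin{abstract}
We prove the Decomposition Theorem, for constant coefficients, for proper
semismall maps from regular schemes of finite type over $\Z$, over $\Z_p$, or
over any excellent Dedekind domain. For projective maps we show that the
intersection forms on the fibers are definite. Their sign comes from a Hodge
Index Theorem, valid in every codimension, for cycles in a fiber of an arbitrary
projective map from a regular scheme. In particular, the inequality conjectured
by Gillet and Soul\'e holds, in its non-strict form, for vertical cycles. All the
results are unconditional.
\end{abstract}

\tableofcontents

\section{Introduction}
Let $X$ be a regular scheme of dimension two and let $f:X\to Y$ contract a curve
to a point. The intersection matrix of the components of the curve is negative
definite \cite{mu,li}, whether or not $X$ is defined over a field.

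\smallskip
The natural setting for this statement in higher dimension is that of
{\em semismall} maps: proper surjective maps such that
$2\dim f^{-1}(y)\leq\dim\cO_{Y,y}$ for every $y\in Y$. For complex projective
varieties, de Cataldo and Migliorini \cite{dcm} proved that the intersection
forms on the fibers are definite. They also showed that the non-degeneracy of
these forms is equivalent to the Decomposition Theorem of \cite{bbd}, in the form
given to it in \cite{bm}, and they pointed to extensions beyond algebraic
varieties as a motivation. In this paper we prove both the definiteness and the
Decomposition Theorem for schemes of mixed characteristic.

\smallskip
Our first result is Theorem \ref{index}. Let $f$ be any projective map from a
regular scheme of finite type over a field or an excellent Dedekind domain, and
let $\eta$ be relatively ample. Let $n$ be the dimension of $X$ along a fiber
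$F$. If $z$ is a cycle of codimension $j\leq n/2$ supported on $F$, and
$\eta^{n-2j+1}z$ vanishes in the cohomology of $F$, then
$$(-1)^j\,z^2\cdot\eta^{n-2j}\geq0 .$$
Equality holds only if $z$ is orthogonal to all the cycles on $F$. For $j=1$ this
is a form of Zariski's Lemma, which is the local ingredient of the arithmetic
index theorems of \cite{mo,yz}. In higher codimension it is the vertical part of
a conjecture of Gillet and Soul\'e \cite{gs}; see Corollary \ref{vertical}. The
known results in that direction, \cite{bgs,ku}, assume semistability and
Grothendieck's standard conjectures for the strata.

\smallskip
Our main results are Theorems \ref{definite} and \ref{dt}. If $f$ is semismall,
then the intersection forms on its fibers are non-degenerate, they are definite
when $f$ is projective, and {\em $Rf_*\Q_\ell$ is, up to a shift, a direct sum of
intersection complexes}. We make no assumption on the reduction of $X$, on its
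ramification, or on the singularities of the fibers.

\medskip
Over a field, the Decomposition Theorem rests on the theory of weights. In mixed
characteristic the required purity is not available. For a map to
${\rm Spec}\,\Z_p$ the theorem would already give the local invariant cycle
theorem, a consequence of the weight-monodromy conjecture which is open in
general; see \cite{sc} for complete intersections. Hansen and Zavyalov \cite{hz}
prove a local version of that conjecture for suitable models of a smooth generic
fiber. Yang \cite{ya} proves the Decomposition Theorem for rigid spaces, that is,
on the generic fiber. Neither covers the points of characteristic $p$ of a
semismall contraction.

\smallskip
We replace weights by positivity, in three steps. In $\S$\ref{field} we work over
the residue field. We show that the intersection numbers of Andr\'e's motivated
classes \cite{an} admit a real specialization for which the Hodge--Riemann
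relations hold. The only deep input is Deligne's Hard Lefschetz Theorem. In
$\S$\ref{fibers} we attach a real Lefschetz module to the closed fiber of a
regular scheme with normal crossings, and we pass to arbitrary schemes by
alterations. In $\S$\ref{semismall} we apply the same argument to a module of
nearby classes, and obtain non-degeneracy.

\smallskip
Several ideas are borrowed. Projective bundles are used as in Bloch--Gieseker
\cite{bg}. The linear algebra of $\S$\ref{snc} is modelled on Guill\'en--Navarro
Aznar \cite{gn} and on Nakano's identity. The passage from ample to nef classes
goes back to \cite{cks,dcm}, and we use it in the form proved by Amini, Huh and
Larson \cite{ahl}.

\smallskip
When $Y$ is a point, Theorem \ref{index} reduces to the non-strict inequality in
the standard conjecture of Hodge type; see \cite{anc,oai} for abelian varieties.
We do not prove that homological and numerical equivalence agree, nor the
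weight-monodromy conjecture. Semismallness is what makes a strict statement
possible without them.

\section{The Hodge--Riemann relations over the residue field}\label{field}
In this section we attach to each smooth projective variety a real vector space,
functorial for correspondences, which satisfies the Hard Lefschetz Theorem and
the Hodge--Riemann relations. We first collect some linear algebra. We then
construct a ring of $\ell$-adic numbers with a homomorphism to $\R$, and show
that it contains the eigenvalues of many operators. Positivity follows from the
reality of these eigenvalues.

\subsection{Polarized modules}\label{pol}
\begin{defi}{\rm
Let $M=\bigoplus_{j=0}^dM^j$ be a finite dimensional real vector space with a
non-degenerate symmetric pairing $(\ ,\ )$ which pairs $M^j$ with $M^{d-j}$. A
self-adjoint operator $\omega$ of degree one {\em polarizes} $M$ if, for
$2j\leq d$, the map $\omega^{d-2j}:M^j\to M^{d-j}$ is bijective and
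$(-1)^j(\omega^{d-2j}x,x)>0$ for every non-zero $x\in M^j$ with
$\omega^{d-2j+1}x=0$. Such an $x$ is {\em primitive}. We call $d$ the
{\em dimension} of $M$.}
\end{defi}
For $x\in M^i$ primitive and $l=d-2i$, set
$$\Lambda\,\omega^ax=a(l-a+1)\,\omega^{a-1}x,\qquad
*\,\frac{\omega^ax}{a!}=(-1)^i\frac{\omega^{l-a}x}{(l-a)!},\qquad
\langle x,x'\rangle=(x,*x').$$
Then $\langle\ ,\ \rangle$ is an inner product. We write $\dagger$ for its
adjoints; thus $\Lambda=\omega^\dagger$. On $M^j$, the operator $(-1)^j*$ is the
Weyl element of the ${\mathfrak{sl}}_2$ generated by $\omega$ and $\Lambda$, so
$*$ is compatible with tensor products. These definitions need only Hard
Lefschetz, and we use them for even $\ell$-adic cohomology as well.

\begin{lm}\label{kahler}
Let $M$, $M'$ be polarized, of dimensions $d$ and $d-1$. Let $r:M\to M'$ be of
degree zero and commute with $\omega$, and let $r^t$ be its transpose for the
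pairings. Then $r^\dagger=[\Lambda,r^t]$ and $(r^t)^\dagger=-[\Lambda,r]$.
\end{lm}
\begin{pf}
We have $(r^t)^\dagger=*r*$. If $x$ is primitive and $l$ is as above, then
$rx=x_0+\omega x_1$ with $x_0,x_1$ primitive. Both $*r*$ and $-[\Lambda,r]$ send
$\omega^ax$ to $a\,\omega^{a-1}x_0-(l-a+1)\,\omega^ax_1$. This is the second
identity. It gives $[\omega,(r^t)^\dagger]=-r$, whose adjoint is the first.
\end{pf}

Let $h$ be a self-adjoint operator of degree one on $M$. Decompose $M$ into
homogeneous Jordan strings $x,hx,\dots,h^lx$, and give $h^ix$ the {\em weight}
$2i-l$. The span $\Wt^a$ of the elements of weight at least $a$ does not depend
on the decomposition. It is preserved by every linear map commuting with $h$, and
$(\Wt^a)^\perp=\Wt^{1-a}$. If $h^{l+1}=0$, then $\Wt^{l+1}=0$. An element of
degree $j$ and weight $a$ in the associated graded space $\Gr\,M$ has
{\em perversity} $p=2j-d-a$.

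The following is \cite{ahl}, Theorems 1.4, 1.7, 1.9 and Corollary 1.10. Compare
\cite{cks}.

\begin{pr}\label{ahl}
Let $M$ be polarized by every element of an open convex cone $\mathcal K$ in a
space of commuting operators, and let $\omega\in\mathcal K$. Let
$h_1,\dots,h_s\in\overline{\mathcal K}$, and let $h$ be a combination of the
$h_i$ with positive coefficients.

\noindent a) The increasing filtration by perversity is independent of $h$, and
it splits over $\R[h_1,\dots,h_s]$.

\noindent b) Let $h$ act on $\Gr\,M$ preserving perversity, and $\omega$
preserving weight. They generate commuting actions of ${\mathfrak{sl}}_2$, graded
by $a$ and by $p$, and $h+\omega$ polarizes $\Gr\,M$. If $\Lambda$ is the adjoint
of $h+\omega$, then $[\omega,\Lambda]=p$.

\noindent c) The kernel $I$ of $\omega$ on the part of perversity zero is a
direct summand of $\Gr\,M$ over $\R[h_1,\dots,h_s]$. It is polarized, of
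dimension $d$, by every such $h$.
\end{pr}

\subsection{A real place}\label{place}
Until the end of $\S$\ref{field}, $k$ is an algebraically closed field and $\ell$
is invertible in $k$. Varieties are smooth, connected and projective over $k$. We
write $H^i(V)=H^i(V,\overline\Q_\ell)$ and trivialize Tate twists. Algebraic
classes have rational coefficients. We use the Weak and Hard Lefschetz Theorems
\cite{de}.

\begin{defi}{\rm
A {\em string of length} $e\geq1$ is a triple $(V,N,x)$, where
$N\subseteq NS(V)_\Q$ is a subspace containing an ample class and
$0\neq x\in H^{\dim V-e}(V)$, such that $N^{e+1}x=0$ and $N^ex$ spans a line over
$\overline\Q_\ell$. We denote by $\Pi\subseteq\overline\Q_\ell$ the set of the
numbers $z$ such that $L'x=zLx$ for some string of length one and some ample
$L,L'\in N$.}
\end{defi}

\begin{lm}\label{semifield}
The set $\Pi$ contains $\Q_{>0}$, does not contain $0$, and is closed under sums,
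products and quotients. For every string of length $e$ and all ample
$L_i,L_i'\in N$, the classes $L_1\cdots L_ex$ and $L'_1\cdots L'_ex$ are non-zero
and their ratio is in $\Pi$.
\end{lm}
\begin{pf}
Hard Lefschetz gives $0\notin\Pi$, and $\PP^1$ gives $\Q_{>0}\subseteq\Pi$. Let
$e\geq2$ and let $V'$ be a smooth member of a multiple of $L_e$. The Gysin map
$H^i(V')\to H^{i+2}(V)$ is injective for $i>\dim V'$. Hence $(V',N,x|_{V'})$ is a
string of length $e-1$. By induction, $L_1\cdots L_ex\neq0$, and changing one
factor multiplies this class by an element of $\Pi$.

Take two strings of length one, with ample classes $L$ and $L'$. Their product is
a string of length two. If $Ax=aLx$ and $A'x'=a'L'x'$, then
$$(A+A')(L+L')(x\otimes x')=(a+a')\,Lx\otimes L'x'.$$
So the ratio of any two numbers $a+a'$ obtained from ample $A,A'$ is in $\Pi$.
Let $z,z'\in\Pi$ come from these strings, with denominators $L$ and $L'$. Since
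ampleness is open, for small rational $\epsilon>0$ each of
$$1,\qquad z=(z-\epsilon)+\epsilon,\qquad z'=\epsilon+(z'-\epsilon),\qquad z+z'$$
is such a number. Thus $z/z'$ and $z+z'$ are in $\Pi$. The rest follows.
\end{pf}

Let $R=\Pi-\Pi$. It is a $\Q$-algebra, and $-1\notin\Pi$. If $z\in\Pi$, then
$C-z\in\Pi$ for large integers $C$, because $CL-L'$ is ample. So $\Pi\cup\{0\}$
is a proper archimedean subsemiring of $R$. By the theorem of Kadison, Dubois and
Krivine (\cite{ma}, Theorem 5.4.4), a ring with such a subsemiring has a ring
homomorphism to $\R$. We fix one:
$$\phi:R\longrightarrow\R .$$

\subsection{The eigenvalues of algebraic classes}
\begin{lm}\label{eigen}
Let $Z$ have dimension $n$, let $L$ be ample, and let $c\in H^{2q}(Z)$ be
algebraic, with $2q>n$ and $Lc=0$. If $0\neq x\in H^{n-q}(Z)$ is primitive and
$cx=\lambda L^qx$, then $\lambda\in R$.
\end{lm}
\begin{pf}
The Chern character $K_0(Z)_\Q\to CH(Z)_\Q$ is onto. Modulo trivial bundles,
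every element of $K_0(Z)$ is a vector bundle: use exact sequences of bundles
$0\to E'\to\cO(-m)^s\to E\to0$ and $0\to\cO(-m)\to\cO^t\to E''\to0$. Since
$c^2=0$, there are bundles $E_\pm$, of the same rank $r\geq q$, with total Chern
classes $1\pm ac$ for some rational $a\neq0$.

Let $W=\PP(E_+)\times_Z\PP(E_-)$, with tautological classes $\xi_\pm$. Up to the
sign of $a$, we have $\xi_\pm^r=\pm ac\,\xi_\pm^{r-q}$. As $Lc=0$, the span of
the classes $L^i\xi_+^b\xi_-^{b'}x$, with $i\leq q$ and $b,b'<r$, is stable under
$N=\langle L,\xi_+,\xi_-\rangle$. So $(W,N,x)$ is a string of length $e=q+2r-2$.
We have
$$(L+s\xi_++t\xi_-)^ex=(st)^{r-1}\big(\alpha+\beta\lambda(s^q-t^q)\big)\,
L^q\xi_+^{r-1}\xi_-^{r-1}x,$$
where $\alpha>0$ and $\beta\neq0$ are rational. The class $L+s\xi_++t\xi_-$ is
ample for small rational $s,t>0$. Comparing $(s,t)$ with $(s,s)$, where
$t\neq s$, we get from Lemma \ref{semifield} that $1+\rho\lambda\in\Pi$ for some
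$\rho\in\Q^\times$.
\end{pf}

We now remove the condition $Lc=0$ and allow matrices. Write $P^{2i}$ for the
primitive part of $H^{2i}(Z)$.

\begin{pr}\label{matrix}
There is an operator $\sigma$ on $H^{\rm ev}(Z)$, equal on each $L^aP^{2i}$ to a
positive rational multiple of $*$, with the following property. Let
$0\leq j_1,\dots,j_m\leq n$, and let $f_{ab}=f_{ba}$ be algebraic classes of
dimension $j_a+j_b$. Then all the eigenvalues of the endomorphism
$G=(f_{ab}\,\sigma)$ of $\bigoplus_aH^{2n-2j_a}(Z)$ are in $R$.
\end{pr}
\begin{pf}
Let $\nu=4n+5$, let $\xi$ be the hyperplane class of $\PP^\nu$, and set
$\tau=\sum_i(-L)^i\xi^{\nu-i}$ on $Z\times\PP^\nu$. Then $(L+\xi)\tau=0$, so
multiplication by $\tau$ amounts to substituting $-L$ for $\xi$. It follows that
$$\tau\cdot*(x\tau)=\sigma_0(x)\,\tau,\qquad
\sigma_0=\sum_i\frac{(\nu-i)!}{i!}\,L^i*L^i .$$
Put $\sigma=2^{n+1-j}\sigma_0$ on $H^{2n-2j}(Z)$. It has the required form.

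Polarize $Q=\PP^1\times\PP^1$ by the sum of the two rulings, and let $\delta$ be
their difference. Then $\delta$ is primitive, $\delta\cdot*\delta=2\,\pt$ and
$*\pt=1$. For $J\subseteq\{1,\dots,t\}$, let $\delta_J$ be the class on $Q^t$
which is $\delta$ on the factors in $J$ and $\pt$ on the others. It has dimension
$|J|$ and is killed by the polarization. The product $\delta_{J'}\cdot*\delta_J$
equals $2^{|J|}\delta_{J'\setminus J}$ if $J\subseteq J'$, and vanishes
otherwise.

Take $t$ large, and choose $2m$ disjoint sets $J_a^\pm$ with
$|J_a^\pm|=n+1-j_a$. On $Z'=Z\times\PP^\nu\times Q^t$, with the product
polarization, set
$$c=\sum_{a,b}f_{ab}\,\tau\,\delta_{J_a^+\cup J_b^-},\qquad
\iota_a^\pm(x)=x\,\tau\,\delta_{J_a^\pm}\quad\big(x\in H^{2n-2j_a}(Z)\big).$$
These classes are killed by the polarization. Their dimensions are $2n+2$ and
$n+1$, and $\dim Z'>4n+4$. The formulas above give
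$$c\cdot*\,\iota_b^\mp(x)=\sum_a\iota_a^\pm\big(f_{ab}\,\sigma x\big).$$
So an eigenvector $(x_a)$ of $G$ gives an eigenvector
$\sum_a(\iota_a^+x_a+\iota_a^-x_a)$ of $c\,*$, with the same eigenvalue. Its
image under $*$ is primitive, and Lemma \ref{eigen} applies to it on $Z'$.
\end{pf}

\subsection{The signature of the intersection forms}
Let $\cB(Z,L)$ be the $\Q$-algebra of endomorphisms of $H^{\rm ev}(Z)$ generated
by $\Lambda$ and by the products with algebraic classes. It contains $*$ and the
projections onto the summands $L^aP^{2i}$.

\begin{pr}\label{words}
If $x\in\cB(Z,L)\cdot1$, then $\int_Zx$ and $\langle x,x\rangle$ are in $R$, and
$\phi\langle x,x\rangle\geq0$.
\end{pr}
\begin{pf}
Set $[x,x']=\int_Z\sigma(x)x'$. It is enough to prove that $[x,x]\in R$ and
$\phi[x,x]\geq0$ for homogeneous $x\in\cB\cdot1=\cB\cdot\pt$. Indeed we can then
project onto the $L^aP^{2i}$, and $\int x$ is a rational multiple of $[x,\pt]$.

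Let $\cU$ be the $\Q$-span of the operators $f\sigma\pi_j$, where $f$ is
algebraic and $\pi_j$ is the projection onto $H^{2j}$. For $s\leq j,j'$, consider
$L^{j'-s}\sigma L^{j-s}\sigma:H^{2j}\to H^{2j'}$. On $L^{j-i}P^{2i}$ it is a
non-zero rational multiple of the natural map to $L^{j'-i}P^{2i}$ if $i\leq s$,
and it is zero if $i>s$. By triangularity, $\cU^2$ contains each of these natural
maps, extended by zero. So $\cU^2$ contains $1$, $\Lambda$ and $\sigma^{-1}$, and
$\cU^3$ contains $f=(f\sigma)\sigma^{-1}$, including $f=1$. Hence every element
of $\cB$ lies in $\cU^r$ for all large $r$. Write $x$ as a sum of terms
$(f_r\sigma)\cdots(f_1\sigma)(\pt)$, with homogeneous $f_i$ and $r\geq2$.

Form a graph with one path of length $r$ for each term, the paths having only
their first and last vertices in common. Attach to each vertex the group
$H^{2j}(Z)$ containing the corresponding partial product. For $s\in\Q$, label the
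$i$-th edge of each path by $s^if_i$. We obtain an operator $G$ as in Proposition
\ref{matrix}, self-adjoint for the sum of the forms $[\ ,\ ]$. Let $v$ be the
class $\pt$ at the first vertex, and let $\pi$ be the projection onto that
vertex. It is a rational multiple of $\pt\cdot\sigma$, so the proposition applies
to $G+u\pi$ for every $u\in\Q$. Now
$$\det(t-G-u\pi)=\det(t-G)\,\big(1-u\mu(t)\big),\qquad
\mu(t)=\sum_{i\geq0}\frac{[G^iv,v]}{[v,v]}\,t^{-i-1}.$$
Therefore $[G^iv,v]\in R$. Apply $\phi$ to the coefficients. The resulting monic
polynomial has only real roots, for rational $u$ and hence for all real $u$. So
the real rational function $\mu^\phi$ takes no non-zero real value off the real
axis. Being an open map, it takes no real value there. Since $\mu^\phi\sim1/t$ at
infinity, it sends the upper half plane to the lower one. Thus
$\mu^\phi=\sum a_i/(t-t_i)$ with $a_i>0$ and $t_i$ real. In particular
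$\phi[G^{2r}v,v]\geq0$.

Finally, $[G^{2r}v,v]=[G^rv,G^rv]$ is a polynomial in $s$ of degree at most
$r(r+1)$, and the coefficient of $s^{r(r+1)}$ is $[x,x]$. Its values at all
rational $s$ are in $R$ and have $\phi\geq0$. The same is then true of $[x,x]$.
\end{pf}

\begin{tm}\label{real}
One can attach to each variety $V$ a finite dimensional graded real vector space
$\HH(V)$, with a non-degenerate pairing $\int_Vxx'$, such that:

\noindent a) algebraic cycles have classes in $\HH(V)$, compatibly with
intersection numbers, and cycles which vanish in $H^*(V)$ have class zero;

\noindent b) Chow correspondences act, compatibly with composition, transposition
and a);

\noindent c) every ample $\R$-divisor polarizes $\HH(V)$, which has dimension
$\dim V$.
\end{tm}
\begin{pf}
Let $\Mot(V)\subseteq H^{\rm ev}(V)$ be the set of the classes $\Gamma_*x'$,
where $(Z,L)$ is arbitrary, $x'\in\cB(Z,L)\cdot1$, and $\Gamma$ is a
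correspondence from $Z$ to $V$. Fix an ample $L_V$ on $V$. The algebra
$\cB(V\times Z,L_V+L)$ contains $\Lambda_Z=-\frac12[\Lambda,[\Lambda,L]]$, and
likewise $\Lambda_V$. Moreover $(\Gamma_*x')\otimes1$ is a non-zero rational
multiple of $\Lambda_Z^{\dim Z}\big(\Gamma\cdot(1\otimes x')\big)$. It follows
that $x\in\Mot(V)$ if and only if $x\otimes1\in\cB(V\times Z,L_V+L)\cdot1$ for
some $(Z,L)$. Replacing $Z$ by products, we see that $\Mot(V)$ is a graded
$\Q$-algebra, stable under correspondences and under $\Lambda_V$ for every $L_V$.
By Proposition \ref{words}, $\int_Vx\in R$ and $\phi\langle x,x\rangle\geq0$ for
$x\in\Mot(V)$.

Let $\HH(V)$ be the quotient of $\Mot(V)\otimes_\Q\R$ by the kernel of the form
$\phi(\int xx')$. It is finite dimensional, since Gram determinants of size
larger than $\dim H^*(V)$ vanish. Correspondences and the $\Lambda_V$ have
transposes, so they descend. The form $\phi\langle\ ,\ \rangle$ on $\HH(V)$ is
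semidefinite and non-degenerate. This proves a), b), and c) for rational classes.

For real classes we use induction on $n=\dim V$. Write $\omega=\sum a_iH_i$, with
$a_i>0$ and $H_i$ smooth and very ample. Let $x\in\HH^j(V)$, with $2j<n$ and
$\omega^{n-2j}x=0$. Then each $x|_{H_i}$ is primitive, and
$\sum a_i\int_{H_i}\omega^{n-1-2j}x^2=0$. So $x|_{H_1}=0$. Hence $H_1x=0$, and
$x=0$ by the rational case. Thus $\omega$ satisfies Hard Lefschetz, and the signs
follow by continuity.
\end{pf}

\section{The Hodge Index Theorem for fibers}\label{fibers}
We now turn to schemes which need not contain a field. We define a module of
vertical classes and a module of nearby classes, and we show that both are
polarized in the presence of normal crossings. An alteration does not preserve
ampleness. Proposition \ref{ih} deals with this difficulty, and the Hodge Index
Theorem follows from it.

\subsection{Vertical classes}\label{vert}
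Let $\mathfrak o$ be either $k$ or a complete discrete valuation ring with
residue field $k$, where $k$ is algebraically closed. Take an affine scheme of
finite type over $\mathfrak o$ and a finite set $\Sigma$ of closed points of its
closed fiber. Let $S$ be its semilocalization at $\Sigma$. Fix functions
$g_1,\dots,g_r$ on $S$ whose common zero set is $\Sigma$. For $W$ proper over
$S$, let $F_W$ be the fiber over $\Sigma$.

We use rational Chow groups, refined Gysin maps and localized Chern characters
over such a base: \cite{fu}, Chapters 6, 17, 18 and $\S$20.1, and \cite{ro}. A
projective map $u$ between regular schemes is a local complete intersection, so
it has a refined Gysin map $u^!$.

\begin{defi}{\rm
An integral regular scheme $W$, projective over $S$, is {\em good} if the product
of those $g_i$ which do not vanish identically on $W$ has a divisor whose support
has strict normal crossings.}
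\end{defi}
The connected strata of this divisor are good. If all the $g_i$ vanish on $W$,
then $W$ is a smooth projective $k$-variety. By de Jong (\cite{dj}, Theorems 4.1
and 6.5), every integral scheme proper over $S$ has a good alteration.

Let $W$ be good. A {\em family} $x$ of degree $j$ on $W$ assigns an element
$x_v\in\HH^j(V)$ to every $k$-morphism $v:V\to F_W$ from a smooth projective
variety. Families can be pulled back, and multiplied by Chern classes. A cycle
$\Gamma\in CH(V\times_kF_W)$ and an element $a\in\HH(V)$ define a family
$$[\Gamma,a]_{v'}=(v'^{\,!}\Gamma)_*a,\qquad v'^{\,!}\Gamma\in CH(V\times_kV'),$$
where $v'^{\,!}$ is the Gysin map of $v':V'\to W$.

\begin{defi}{\rm
The module $M(W)$ of {\em vertical classes} is the span of these families.}
\end{defi}
Write $v_*a$ for $[\Gamma,a]$ when $\Gamma$ is the graph of $v$. Altering the
components of $\Gamma$, we see that the $v_*a$ span $M(W)$. For $x\in M(W)$ set
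$$(v_*a,x)=\int_Va\,x_v .$$
We have $v'^{\,!}[V]=v'^{\,!}v^![W]=v^![V']$, by the commutativity of Gysin maps.
So this pairing is symmetric, and hence well defined. It is non-degenerate by
construction. If $W=F_W$, then $M(W)=\HH(W)$.

Let $u:W'\to W$ be a map of good schemes. Then
$u^*[\Gamma,a]=[u^!\Gamma,a]$ is vertical. The transpose of $u^*$ is
$u_*[\Gamma,a]=[u_*\Gamma,a]$. Thus the self-intersection formula and transversal
base change pass from Chow groups to $M$. Finally,
$u_*u^![V]=v^!u_*[W']$, whence
\begin{equation}\label{proj}
(u^*x,u^*x')=
\begin{cases}
m\,(x,x')&\text{if }\dim W'=\dim W\text{ and }u_*[W']=m[W],\\
(c_1(D)x,x')&\text{if }\dim W'=\dim W-1\text{ and }u_*[W']=D .
\end{cases}
\end{equation}

\begin{defi}{\rm
Let $g$ be one of the $g_i$. If $g=0$ on $W$, set $\Psi_g(W)=0$. Otherwise write
$\dv(g)=\sum a_iD_i$. The module $\Psi_g(W)$ of {\em nearby classes} is the space
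of the families on $W$ whose restriction to every $D_i$ is vertical, modulo
$M(W)$. Its pairing is $\sum a_i(x|_{D_i},x'|_{D_i})$.}
\end{defi}
It is contravariant in $W$. We check below that the pairing is well defined.

\subsection{The case of normal crossings}\label{snc}
\begin{pr}\label{local}
Let $W$ be good. Every ample $\R$-divisor polarizes $M(W)$ and $\Psi_g(W)$. Their
dimensions are $\dim W$ and $\dim W-1$.
\end{pr}
\begin{pf}
We use induction on $\dim W$. If $W=F_W$, this is Theorem \ref{real}. Otherwise
let $g\neq0$ on $W$ and $\dv(g)=\sum a_iD_i$. Put $D_J=\bigcap_{i\in J}D_i$ and
$C_p=\bigoplus_{|J|=p}M(D_J)$. Then $C_0=M(W)$, and $C_p$ is polarized for
$p\geq1$.

Let $\rho:C_p\to C_{p+1}$ be the alternating sum of the restrictions, the one
along $D_i$ being multiplied by $\sqrt{a_i}$. Let $\gamma=\rho^t$. Then
$$\rho^2=\gamma^2=0,\qquad\rho\gamma+\gamma\rho=\sum a_i\,c_1(D_i)=0 .$$
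Every $v:V\to F_W$ factors through some $D_i$, so $C_0=\gamma C_1$. Between the
$C_p$ with $p\geq1$, Lemma \ref{kahler} gives $\rho^\dagger=[\Lambda,\gamma]$ and
$\gamma^\dagger=-[\Lambda,\rho]$. Commuting the relations above with $\Lambda$,
we get
$$\rho\gamma^\dagger+\gamma^\dagger\rho=0\ \text{ on }C_1,\qquad
\rho\rho^\dagger+\rho^\dagger\rho=\gamma\gamma^\dagger+\gamma^\dagger\gamma\
\text{ on }C_2 .$$
The pairs $(\rho,\gamma^\dagger)$ and $(\gamma,\rho^\dagger)$ each span a
representation of ${\mathfrak{sl}}_2$. So the common kernel of either pair is
stable under ${\mathfrak{sl}}_2$, and is therefore polarized.

Let $K=\ker\rho\cap\ker\gamma^\dagger\subseteq C_2$. For $x\in C_1$, let
$\kappa(x)$ be the orthogonal projection of $\rho x$ to $K$, and let
$u=\rho x-\kappa(x)$. Since $\rho u=0$, the relations show that
$\gamma^\dagger\gamma u\in K$. So
$\|\gamma u\|^2=\langle u,\gamma^\dagger\gamma u\rangle=0$. Hence
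$\gamma\rho x=\gamma\kappa(x)$, and
$$(\gamma x,\gamma x')=(\rho\gamma x,x')=-(\gamma\rho x,x')
=-(\kappa x,\kappa x').$$
On $K$ we have $\|\rho^\dagger u\|=\|\gamma u\|$. The image $K_+$ of $\kappa$ is
the orthogonal complement in $K$ of
$K\cap\ker\rho^\dagger=K\cap\ker\rho^\dagger\cap\ker\gamma$, so it is polarized.
The pairings on $M(W)$ and $K_+$ are non-degenerate. Therefore
$\gamma x\mapsto\kappa(x)$ is an isomorphism $M(W)\to K_+$. It commutes with
$\omega$, lowers the degree by one and changes the sign of the pairing. This
proves the assertion for $M(W)$.

The map $x\mapsto(\sqrt{a_i}\,x|_{D_i})$ identifies the families which are
vertical on every $D_i$ with $\ker\rho\subseteq C_1$. It sends $M(W)$ onto
$\rho\gamma C_1=\gamma K_+=\gamma K$, which pairs to zero with $\ker\rho$. If
$x\in\ker\rho$, then $\gamma^\dagger x\in K$. So $x$ is orthogonal to $\gamma K$
if and only if $\gamma^\dagger x=0$. Thus
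$\Psi_g(W)\simeq\ker\rho\cap\ker\gamma^\dagger\subseteq C_1$, compatibly with
$\omega$ and with the pairings.
\end{pf}

\begin{lm}\label{projpsi}
Formula (\ref{proj}) holds for $\Psi_g$ when $W'$ is an alteration of $W$ or of a
prime divisor of $W$.
\end{lm}
\begin{pf}
We may assume that $g\neq0$ on $W$. Suppose first that $W'$ maps to $D_j$. Then
$\Psi_g(W')=0$. The family $c_1(D_j)x$ is the direct image of $x|_{D_j}$, as one
checks on each $D_i$. So it is vertical, and both sides vanish.

In the other cases, for an integral $Z\subseteq\dv(g)$ let $(x,x')_Z$ be the
pairing computed in $M$ of a good alteration of $Z$, divided by the degree. By
(\ref{proj}) for $M$, it is independent of the alteration. Extend it linearly to
cycles. Applying (\ref{proj}) to the components of the divisor of $g$ on $W'$, we
get $(u^*x,u^*x')=(x,x')_{u_*\dv(g)}$. The cycle $u_*\dv(g)$ is $m\,\dv(g)$ in
the first case and $\sum a_i\,D|_{D_i}$ in the second. We conclude by
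(\ref{proj}) on the $D_i$.
\end{pf}

\subsection{Inductive study of singular schemes}
Let $\cH$ denote either $M$ or $\Psi_g$. Set $d(T)=\dim T$ in the first case and
$d(T)=\dim T-1$ in the second. For an alteration $W'\to W$ of good schemes, the
map $\cH(W)\to\cH(W')$ has a left inverse, a multiple of its transpose, which
commutes with the divisor classes of $W$.

Let $T$ be integral and projective over $S$. A {\em class of degree $j$ on $T$}
is a collection of elements $x_W\in\cH^j(W)$, one for every good $W\to T$,
compatible with pull-back. The next proposition says that such classes behave
like elements of intersection cohomology. We prove it together with the lemma
which follows it.

\begin{pr}\label{ih}
Let $h$ be an ample $\Q$-divisor on $T$, let $x$ be a class of degree $j$ on $T$,
and let $b=2j-d(T)$. Weights are taken with respect to $h$.

\noindent a) We have $x_W\in\Wt^b$ for every good $W\to T$.

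\noindent b) Let $W\to T$ be a good alteration, with $\omega$ ample on $W$. Then
$x_W$ has perversity at most zero, and its image $\bar x$ in perversity zero lies
in the module $I$ of Proposition \ref{ahl}. The map $x\mapsto\bar x$ commutes
with $h$, and $(\bar x,\bar x')=(x_W,x'_W)$.
\end{pr}

\begin{lm}\label{nakano}
Let $W$ be good, and let $h$ be the pull-back of an ample $\Q$-divisor under a
generically finite map to a projective $S$-scheme. Let $x\in\cH^j(W)$ and
$b=2j-d(W)$. Suppose that $x_{W'}\in\Wt^b$ for every good $W'\to W$ with
$\dim W'<\dim W$. Then $x\in\Wt^b$.
\end{lm}
\noindent{\em Proof of the lemma, assuming the proposition in lower dimension.}
By Kodaira's Lemma there are an ample $\Q$-divisor $\omega$, prime divisors $E_i$
with good alterations $u_i:W_i\to E_i$, and numbers $b_i>0$ such that
$$h=\omega+\sum b_i\,u_{i*}[W_i].$$
Choose $\epsilon>0$ with $\omega-\epsilon h$ ample. Apply Proposition \ref{ahl}
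to $\cH(W_i)$ and to the nef classes $h$ and $\omega-\epsilon h$. We obtain a
module $I_i$, polarized by $\omega+th$ for all $t>-\epsilon$.

Every element of $\cH(W)$ defines a class on $E_i$, and $\omega$ is ample on
$E_i$. So Proposition \ref{ih}, for $(E_i,\omega)$, gives a map
$r_i:\cH(W)\to I_i$. By parts a) and c) of Proposition \ref{ahl}, $r_i$ is the
composition of $u_i^*$ with an $\R[h,\omega]$-linear map $\cH(W_i)\to I_i$. In
particular $r_ix\in\Wt^b$. By (\ref{proj}) and Lemma \ref{projpsi},
$$\sum b_i\,r_i^tr_i=h-\omega .$$
Now pass to the graded spaces for the weight filtration of $h$, on $\cH(W)$ and
on the $I_i$. They are polarized by $h+\omega$, and the $r_i$ induce maps
commuting with $h+\omega$. Since $h$ raises weights, the last identity becomes
$\sum b_i\,r_i^tr_i=-\omega$. Commute it with $\Lambda$. Lemma \ref{kahler} and
Proposition \ref{ahl}.b) give
$$\sum b_i\big(r_i^\dagger r_i-r_i^t(r_i^t)^\dagger\big)=[\omega,\Lambda]=p .$$
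Suppose that $x$ has a non-zero leading term $\tilde x$ of weight $a<b$. Then
$\tilde x$ has perversity $b-a>0$, and $r_i\tilde x=0$ for all $i$. So
$(b-a)\|\tilde x\|^2=-\sum b_i\|(r_i^t)^\dagger\tilde x\|^2\leq0$, a
contradiction. \hspace*{\fill}$\Box$\medskip

\noindent{\em Proof of the proposition, by induction on $\dim T$.}
If $W\to T$ is not dominant, then $x$ restricts to a class on the image, and
$x_W\in\Wt^{b+1}$ by induction. If $W\to T$ is an alteration, Lemma \ref{nakano}
then gives $x_W\in\Wt^b$. Let $W\to T$ be any dominant map. Some good alteration
$W'$ of $W$ maps to a good alteration of $T$, so $x_{W'}\in\Wt^b$. Applying the
left inverse of $\cH(W)\to\cH(W')$, we get a).

For b), the bound on the perversity is a). Let $E$ be a prime divisor of $W$,
with a good alteration $W'\to E$, and let $x'\in\Wt^{-b}\cH(W)$. Then
$x_{W'}\in\Wt^{b+1}$ pairs to zero with $x'_{W'}\in\Wt^{-b}$. Therefore
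$(c_1(E)x_W,x')=0$, that is, $c_1(E)x_W\in\Wt^{b+1}$. It follows that
$\omega x_W\in\Wt^{b+1}$, which means $\bar x\in I$. The last assertion holds
because perversity at most zero is orthogonal to negative perversity.
\hspace*{\fill}$\Box$

\subsection{The Hodge Index Theorem}\label{hit}
From now on, $A$ is a field or an excellent Dedekind domain, and $f:X\to Y$ is a
proper map of schemes of finite type over $A$, with $X$ regular and connected.
Let $y\in Y$, let $F=f^{-1}(y)$ be non-empty, and put
$X_y=X\times_Y{\rm Spec}\,\cO_{Y,y}$ and $n=\dim X_y$. We fix $\ell$ invertible
in $k(y)$.

Let $z$ be a $\Q$-cycle of codimension $j$ in $X_y$, supported on $F$. It defines
a combination $\cO_z$ of perfect complexes. We also write $z$ for the class
$\ch_j(\cO_z)$. For a cycle $w$ of dimension $j$ on $F$, the intersection number
is $z\cdot w=\deg(\ch_j(\cO_z)\cap w)$.

We reduce to the setting of $\S$\ref{vert}. Let $\mathfrak p\subseteq A$ be the
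image of $y$. Lift a transcendence basis of $k(y)/k(\mathfrak p)$ to
$t_1,\dots,t_s\in\cO_{Y,y}$, and let $A'=A[t]_{\mathfrak pA[t]}$. This is a field
or a discrete valuation ring. The ring $\cO_{Y,y}$ is the local ring of a scheme
of finite type over $A'$ at a closed point of its closed fiber. Choose a flat
local extension $A'\to\mathfrak o$, preserving the maximal ideal, with
$\mathfrak o$ complete and with residue field $k$ an algebraic closure of that of
$A'$. After this base change, let $\Sigma$ be the set of points above $y$, let
$S$ be the semilocal scheme, and let the $g_i$ generate the maximal ideal of $y$.

The scheme $X_S$ is flat over $X_y$ and has pure dimension $n$. It need not be
regular. For every good $W\to X_S$, the localized Chern character of $\cO_z$
gives a cycle $z\cap[W]$ on $F_W$. It commutes with Gysin maps, so the family
$z_W=(v^*z)_v$ is the one defined by this cycle. Thus $z_W$ is vertical, and $z$
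is a class on each irreducible component $T$ of $X_S$.

Choose good alterations $W_T\to T$. The localized Chern character of $\cO_z$
sends $[X_y]$ to the cycle $z$, and it commutes with flat pull-back and proper
push-forward. So there are constants $c_T>0$ such that
\begin{equation}\label{sum}
\zeta\cdot z=\sum_Tc_T\,\deg\big(\zeta\cap(z\cap[W_T])\big)
\end{equation}
for every Chern polynomial $\zeta$ of degree $n-j$ on $X_y$. If the family
$\zeta_{W_T}$ is vertical, the degree on the right is the pairing
$(z_{W_T},\zeta_{W_T})$.

\begin{tm}\label{index}
(Hodge Index Theorem for fibers) Let $f$ be projective and let $\eta$ be
relatively ample. Let $z$ be a cycle of codimension $j\leq n/2$ supported on $F$,
such that $\eta^{n-2j+1}z$ vanishes in the $\ell$-adic cohomology of the
geometric fiber. Then
$$(-1)^j\,z^2\cdot\eta^{n-2j}\geq0 .$$
Equality holds if and only if $z\cdot w=0$ for every cycle $w$ of dimension $j$
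on $F$.
\end{tm}
\begin{pf}
By Theorem \ref{real}.a), the family $\eta^{n-2j+1}z_W$ is zero for every $W$.
Apply Proposition \ref{ih} to each $T$, with $\cH=M$ and $h=\eta$. The element
$\bar z$ is primitive in a module polarized by $\eta$. So
$(-1)^j(z_{W_T},\eta^{n-2j}z_{W_T})\geq0$, with equality only if $\bar z=0$. The
inequality follows from (\ref{sum}). In case of equality,
$(z_{W_T},w_{W_T})=(\bar z,\bar w)=0$ for all $T$ and $w$, so $z\cdot w=0$. For
the converse, take $w=\eta^{n-2j}\cap z$.
\end{pf}

\begin{cor}\label{vertical}
Let $X$ be a regular connected scheme of dimension $n$, flat and projective over
$\Z$, and let $\overline L$ be a hermitian line bundle with $L$ ample. Let $z$ be
a cycle of codimension $j\leq n/2$ supported on closed fibers, with
$L^{n-2j+1}z=0$ in $CH(X)_\Q$. Then
$(-1)^j\,\widehat{\deg}\big((z,0)^2\,\widehat c_1(\overline L)^{n-2j}\big)\geq0$.
\end{cor}
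\begin{pf}
Write $z=\sum z_p$. On the fiber over $p$, the class $z$ restricts to the same
class as $z_p$, so Theorem \ref{index} applies to $z_p$. The arithmetic degree is
$\sum_p(z_p^2\cdot L^{n-2j})\log p$.
\end{pf}

\section{The topology of semismall maps}\label{semismall}
We keep the notation of $\S$\ref{hit} and assume that $f$ is semismall. We first
show that cohomology classes of middle degree become vertical on every good
scheme over $X$. This gives the non-degeneracy of the intersection forms, and the
Decomposition Theorem follows as in \cite{dcm}.

\subsection{The bilinear forms at the relevant points}
Since $f$ is generically finite, $n=\dim\cO_{Y,y}$. We say that $y$ is
{\em relevant} if $n=2m$ and $\dim F=m$. Semismallness means that $X\times_YX$
has the same dimension as $X$, locally over $Y$. This bound persists after the
base change of $\S$\ref{hit}, which is flat with zero-dimensional closed fiber.
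Applying it to $T\times_ST$, we get
\begin{equation}\label{ss}
2\dim T-\dim f(T)\leq n\qquad\text{for every integral closed }T\subseteq X_S .
\end{equation}

\begin{pr}\label{vanish}
Let $n=2m$, and let $\zeta=\ch_m(E)$ for a perfect complex $E$ on $X_y$. Then the
family $\zeta_W$ is vertical for every good $W\to X_S$.
\end{pr}
\begin{pf}
We use induction on the dimension of the image $T$ of $W$. If $T$ lies over
$\Sigma$, then $M(W)=\HH(W)$ and the assertion is clear. Otherwise choose
$g=g_i$ which is non-zero on $T$. By induction, $\zeta$ is vertical on every good
scheme which maps to $T$ without dominating it. This applies to the components of
$\dv(g)$. So $\zeta$ defines an element of $\Psi_g^m(W')$ for every good
$W'\to T$, and this element is zero when $W'$ is not dominant. We must show that
it is always zero.

Let $e=\dim T-\dim f(T)$. A transcendence basis of the function field of $T$ over
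that of $f(T)$ gives a rational map to $\PP^e_S$. Choose a good alteration $W_0$
of $T$ on which it is a morphism. This morphism is generically finite. Let $h$ be
the pull-back of the hyperplane class. By Lemma \ref{nakano}, the class of
$\zeta$ in $\Psi_g(W_0)$ lies in $\Wt^b$, where
$$b=2m-(\dim T-1)\geq e+1$$
by (\ref{ss}). But $h^{e+1}=0$, so $\Wt^{e+1}=0$ and the class vanishes.

Finally, some good alteration $W'$ of $W$ maps to $W_0$ over $T$, and
$\Psi_g(W)\to\Psi_g(W')$ is injective.
\end{pf}

Let $y$ be relevant. After replacing $(Y,y)$ by an \'etale neighborhood, we may
assume that the components $Z_1,\dots,Z_l$ of $F$ of dimension $m$ are
geometrically irreducible. If $X$ becomes disconnected, we treat its connected
components separately. The {\em intersection form at $y$} is the matrix
$\|Z_i\cdot Z_j\|$.

\begin{tm}\label{definite}
(Hodge Index Theorem for semismall maps) Let $f:X\to Y$ be a proper semismall map
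of schemes of finite type over $A$, with $X$ regular. The intersection form at
every relevant point is non-degenerate. If $f$ is projective, then
$(-1)^m\|Z_i\cdot Z_j\|$ is positive definite.
\end{tm}
\begin{pf}
We first construct test classes. Let $x$ be a regular closed point of $Z_i$ lying
on no other component of $F$. Lift a regular system of parameters of
$\cO_{Z_i,x}$ to $\cO_{X,x}$. Its zero scheme meets $F$ transversally at the
isolated point $x$. By Zariski's Main Theorem, after a further \'etale base change
this germ is represented by a closed subscheme $C_i\subseteq X$, finite over $Y$
and meeting $F$ only at $x$. Put $\zeta_i=\ch_m(\cO_{C_i})$. Then
$\zeta_i\cdot Z_i>0$, and $\zeta_i\cdot Z_j=0$ for $j\neq i$.

Let $z=\sum a_iZ_i$ satisfy $z\cdot Z_j=0$ for all $j$. A class in $H^{2m}$ of
the geometric fiber is determined by its degrees on the $Z_j$, so the class of
$z$ there is zero. Hence the family $z_W$ is zero for every good $W$. The family
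$(\zeta_i)_W$ is vertical by Proposition \ref{vanish}. So (\ref{sum}) gives
$$\zeta_i\cdot z=\sum_Tc_T\,\big(z_{W_T},(\zeta_i)_{W_T}\big)=0,$$
and $a_i=0$. This proves non-degeneracy.

If $f$ is projective, then $\eta z$ has class zero for every $z=\sum a_iZ_i$,
because $H^{2m+2}$ of the geometric fiber vanishes. By Theorem \ref{index}, the
form is $(-1)^m$-semidefinite. Being non-degenerate, it is definite.
\end{pf}

\subsection{The Decomposition Theorem}
Let $\ell$ be invertible on $Y$. For a point $x$ above $\mathfrak p\subseteq A$,
put $\delta(x)={\rm trdeg}\,k(x)/k(\mathfrak p)+\dim A/\mathfrak p$. We use the
perverse $t$-structure attached to this dimension function \cite{bbd,ga}, and
Gabber's theorems on absolute purity and duality \cite{ilo}.

At a relevant point $y$, the stalk of $R^{2m}f_*\Q_\ell(m)$ is the permutation
representation on the $m$-dimensional components of the geometric fiber. It
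defines a local system $\mathcal L_y$, with finite monodromy, on a dense open
subset of $\overline{\{y\}}$. In particular $\mathcal L_y$ is semisimple.

\begin{tm}\label{dt}
Let $f:X\to Y$ be a proper semismall map of schemes of finite type over a field
or an excellent Dedekind domain, with $X$ regular and connected. There is a
canonical isomorphism
$$Rf_*\Q_\ell[\delta(X)]\;\simeq\;\bigoplus_{y\ {\rm relevant}}
IC_{\overline{\{y\}}}\big(\mathcal L_y(-m_y)\big),\qquad m_y=\dim f^{-1}(y).$$
In particular the direct image is a semisimple perverse sheaf.
\end{tm}
\begin{pf}
Put $K=Rf_*\Q_\ell[\delta(X)]$. By absolute purity, $K$ is self-dual up to a
twist. By semismallness it satisfies the support condition, so it is perverse.
Suppose that the theorem holds over an open set $U\neq Y$, and let $y$ be a
generic point of the complement. After shrinking $Y$ around $U\cup\{y\}$, we may
assume that $Y\setminus U$ is regular and irreducible, and that $i^*K$ and $i^!K$
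have lisse cohomology on it. Here $i$ is the closed imbedding, and $j$ will
denote that of $U$. Consider
$$\alpha:{}^p\!H^0(i^!K)\longrightarrow{}^p\!H^0(i^*K).$$
Its source and target are shifted local systems, dual to each other up to a
twist. They vanish unless $y$ is relevant.

Let $y$ be relevant, and let $X'$ be the base change of $X$ to the strict
henselization at $y$, with closed fiber $F'$. The stalk of $\alpha$ is
$$H^{2m}_{F'}(X',\Q_\ell)\longrightarrow H^{2m}(X',\Q_\ell)
=H^{2m}(F',\Q_\ell).$$
The classes $\ch_m(\cO_{Z_i})$ vanish off $F'$, so they lie in the image. By
Theorem \ref{definite} they span the target. Hence $\alpha$ is onto, and so it is
an isomorphism.

The maps $i_*{}^p\!H^0(i^!K)\to K\to i_*{}^p\!H^0(i^*K)$ therefore split off a
direct summand of $K$, canonically. It is
$i_*\mathcal L_y(-m_y)[\delta(y)]$ if $y$ is relevant, and zero otherwise. Its
complement has neither a subobject nor a quotient supported on $Y\setminus U$, so
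it is $j_{!*}j^*K$. The theorem thus holds over a larger open set, and we
conclude by noetherian induction.
\end{pf}

\begin{rmk}{\rm
Let $Y$ be of finite type over $\Z[1/\ell]$ and admit a semismall resolution.
Then $IC_Y$ is a direct summand of $Rf_*\Q_\ell[\delta(X)]$. By \cite{de},
applied to the fibers, the stalk of $\mathcal H^i(IC_Y)$ at every closed point
has weights at most $i+\delta(Y)$. Thus Gabber's purity theorem holds for $Y$ at
all the primes different from $\ell$, including those of bad reduction.}
\end{rmk}

\end{document}
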